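\documentclass[11pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\ind}[1]{\mathrel{\perp_{#1}}}
\newcommand{\up}{\mathord{\uparrow}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\CSP}{CSP}
\newcommand{\F}{\mathcal F}
\newcommand{\K}{\mathcal K}
\newcommand{\I}{\mathcal I}

\title[Constraint Satisfaction and Mixing Independence]{Constraint Satisfaction over Homogeneous Structures with Mixing Independence}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{homogeneous structure, reduct, constraint satisfaction, Ramsey theory, polymorphism, stationary independence}

\begin{document}

\begin{abstract}
We prove the Bodirsky--Pinsker dichotomy conjecture for all reducts of every finitely bounded homogeneous structure with two properties: its linearly ordered finite substructures form a Ramsey class, and it has a stationary independence relation under which long independent chains have independent ends. The constraint satisfaction problem of such a reduct is NP-complete or reduces to that of a finite structure with a cyclic polymorphism. The proof requires no classification of reducts or of minimal functions. It applies uniformly to homogeneous metric spaces with bounded integer distances, to the universal structures defined by finitely many forbidden homomorphisms, and to structures with free amalgamation, in each case with arbitrary first-order constraints, equalities included.
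\end{abstract}
\maketitle

\section{Introduction}

\subsection{Reducts and constraint satisfaction}
A \emph{reduct} of a structure $B$ is a structure $\Gamma$ on the same domain with finitely many relations, each first-order definable in $B$. The problem $\CSP(\Gamma)$ asks whether a given finite structure maps homomorphically to $\Gamma$. It lies in NP when $B$ is homogeneous and \emph{finitely bounded}, that is, when the finite substructures of $B$ are described by finitely many forbidden substructures, called \emph{bounds}. Bodirsky and Pinsker conjectured that in this situation $\CSP(\Gamma)$ is in P unless the polymorphisms of $\Gamma$ witness NP-hardness; see~\cite{BPP,BOP}. This would extend the finite dichotomy of Bulatov and Zhuk~\cite{Bul,Zhuk}. See~\cite{BBHS} for a recent account of the programme.

\subsection{From the random graph to a class of structures}
Bodirsky and Pinsker determined the minimal functions on the random graph~\cite{Min}, and building on this they proved the dichotomy for its reducts~\cite{Schaefer}. The conjecture is also known for reducts of $(\mathbb Q;<)$~\cite{BK}, of all homogeneous graphs~\cite{BMPP}, of unary structures~\cite{BM}, of the random tournament~\cite{MP}, and of homogeneous hypergraphs from a large class~\cite{MNP}, and for the logic MMSNP~\cite{BMM}. These proofs use specific features of the base structures. Our aim is a single proof from general hypotheses.

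\subsection{Model theory: Independence}
We keep two features of the random graph. One is the Ramsey property of its ordered finite subgraphs. The other is a canonical way of amalgamating, formalized as a stationary independence relation~\cite{TZ,Li}. Amalgamation need not be free. In a metric space, for instance, the distance between two points is influenced by paths through other points. We require only that such influence dies out after a bounded number of steps, and we call this \emph{mixing}.

We do not settle the full conjecture. Mixing fails for $(\mathbb Q;<)$ and for an equivalence relation with infinitely many infinite classes, so base structures of these kinds are outside our theorem.

\subsection{Ramsey theory and universal algebra}
As in~\cite{Min,BPT}, Ramsey theory turns polymorphisms into canonical functions, which act on finite sets of types. Bodirsky and Mottet~\cite{BM} showed how this action can yield a reduction to a finite CSP. If the action contains a two-element set on which only projections act, one wants to deduce hardness. For this the projection must not depend on the canonical function chosen; this is the unique interpolation property of Bodirsky and Bodor~\cite{BB}. Mixing lets us connect any two choices by boundedly many small steps, and most of our work consists in showing that a small step cannot change the projection.

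Mottet, Nagy and Pinsker~\cite{MNP} observed that the operations needed by an algorithm may depend on an ordering of the variables, and that this conflicts with equality constraints. We therefore treat equalities and injective tuples separately, and combine the two by means of free algebras. The use of all small algebras at once resembles the lifted languages of~\cite{KRT}. The proof of Proposition~\ref{prop:patterns} uses the mashups of~\cite{BM}, and Lemma~\ref{lem:twists} is modelled on Sims's sifting for permutation groups.

\subsection{Structure of this paper}
Section~\ref{sect:results} states the theorem. Section~\ref{sect:cor} derives corollaries and is not needed later. Section~\ref{sect:ramsey} provides the Ramsey-theoretic tools and a hardness criterion, and Section~\ref{sect:unary} deals with unary functions. We construct cyclic operations on equality patterns in Section~\ref{sect:patterns} and on injective tuples in Section~\ref{sect:local}. Section~\ref{sect:reduction} assembles the algorithm.

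\section{Results}\label{sect:results}

\subsection{The dichotomy}
Throughout, $B$ is a countably infinite homogeneous structure in a finite relational signature. The \emph{type} of a tuple over a finite set $C$ is its orbit under the pointwise stabilizer of $C$ in $\Aut(B)$. The orbits of single elements are called \emph{sorts}. We write $AC$ for $A\cup C$, and treat tuples as sets where convenient.

\begin{defn}
An $\Aut(B)$-invariant relation $A\ind{C}D$ on finite subsets of $B$ is a \emph{mixing independence relation} iff the following hold.
\begin{enumerate}
\item[(I1)] $A\ind{C}D$ is equivalent to $AC\ind{C}CD$, and implies $A\cap D\subseteq C$.
\item[(I2)] For every tuple $a$ and all $C,D$ there is a tuple $a'$ of the same type as $a$ over $C$ with $a'\ind{C}D$. The type of $a'$ over $CD$ is uniquely determined.
\item[(I3)] If $A\ind{C}D$, $A_0\subseteq A$, and $D_0,D_1\subseteq D$, then $A_0\ind{CD_0}D_1$.
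\item[(I4)] If $A\ind{C}D$ and $A'\ind{CA}D$, then $AA'\ind{C}D$.
\item[(I5)] There is $m\geq 1$ with the following property. If any two of $Z_0,\dots,Z_m$ intersect in $C$, and $Z_{j+1}\ind{Z_j}Z_0\cdots Z_j$ for all $j<m$, then $Z_m\ind{C}Z_0$.
\end{enumerate}
\end{defn}

Symmetry is not assumed. By (I1) and (I2), $B$ has \emph{no algebraicity}: the type over $C$ of an element outside $C$ has infinitely many realizations. Hence $B$ has a generic linear order $<$, meaning that $(B,<)$ is homogeneous and embeds every ordering of every finite substructure of $B$. We call $B$ \emph{order-Ramsey} iff the finite substructures of $(B,<)$ form a Ramsey class.

For an $n$-ary function $f$ and $\rho\colon[n]\to[n']$, the \emph{minor} $f^\rho$ is $(x_1,\dots,x_{n'})\mapsto f(x_{\rho(1)},\dots,x_{\rho(n)})$. We call a reduct $\Gamma$ \emph{hard} iff one can assign a coordinate $\xi(f)\in[n]$ to each $n$-ary polymorphism $f$ so that $\xi(f^\rho)=\rho(\xi(f))$, and so that for each $n$ the value $\xi(f)$ depends only on the restriction of $f$ to a fixed finite set. This is a uniformly continuous minor-preserving map to the projections. By~\cite{BOP}, such a map exists iff $\Gamma$ pp-constructs $K_3$, and then $\CSP(\Gamma)$ is NP-hard. An operation of arity at least two is \emph{cyclic} iff it is invariant under cyclic shifts of its arguments.

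\begin{thm}\label{thm:main}
Let $B$ be a finitely bounded homogeneous structure which is order-Ramsey and has a mixing independence relation. For every reduct $\Gamma$ of $B$, one of the following cases applies.
\begin{enumerate}
\item $\Gamma$ is hard, and $\CSP(\Gamma)$ is NP-complete.
\item $\CSP(\Gamma)$ reduces in polynomial time to the CSP of a finite structure with a cyclic polymorphism, and is in P.
\end{enumerate}
\end{thm}

\subsection{Results on finite algebras that we use}
The CSP of a finite structure with a cyclic polymorphism is in P~\cite{Bul,Zhuk}. A \emph{projective factor} of an algebra is a subuniverse $S$ with a two-class congruence $\sim$ such that all operations act as projections on $S/{\sim}$.

\begin{fact}[from~\cite{BJ,BaK}]\label{fact:cyclic}
A finite idempotent algebra without a projective factor has a cyclic term operation of arity $p$ for every prime $p$ larger than its size.
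\end{fact}

We add three standard remarks.
\begin{enumerate}
\item[(a)] Cyclic operations $f,g$ of arities $n,p$ yield one of arity $np$: apply $g$ to the variables in each residue class modulo $n$, and $f$ to the results.
\item[(b)] If $p$-ary terms $f,g$ are cyclic on two algebras respectively, then $f$ applied to the $p$ cyclic shifts of $g$ is cyclic on both.
\item[(c)] Let $(S,\sim)$ be a projective factor of an idempotent algebra, with $S$ minimal. If a homomorphism is not constant on $S$, then its image has a projective factor. Indeed, its fibres in $S$ are proper subuniverses, so each lies in one $\sim$-class.
\end{enumerate}

\section{Model-theoretic and logical corollaries}\label{sect:cor}

Let $\F$ be a finite set of finite connected structures, each with at least one atom. A structure is \emph{$\F$-free} iff no member of $\F$ maps homomorphically to it. Universal $\F$-free structures go back to~\cite{CSS}; we use the following homogeneous version (compare~\cite{HN}). Let $m\geq2$ bound the arities and the sizes of the members of $\F$. Take a relation symbol for each connected structure $Q$ with at most $m$ elements and each non-empty tuple of distinct \emph{roots} in $Q$. Expand a structure $W$ to $W^*$ by letting this symbol hold on the images of the roots under homomorphisms $Q\to W$. Let $\K$ consist of the substructures of the $W^*$ with $W$ finite and $\F$-free; we call $W$ a \emph{witness} for these substructures. We shall see that $\K$ is the age of a homogeneous structure $B_\F$.

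\begin{cor}\label{cor:examples}
The dichotomy of Theorem~\ref{thm:main} holds for all reducts of
\begin{enumerate}
\item the universal homogeneous metric space with distances in $\{0,\dots,\delta\}$, for any $\delta\geq 1$;
\item the structures $B_\F$;
\item the finitely bounded homogeneous structures with free amalgamation.
\end{enumerate}
\end{cor}

\begin{proof}
In (3), free amalgamation satisfies (I1)--(I5) with $m=2$, and the Ramsey property is the theorem of Ne\v{s}et\v{r}il and R\"odl~\cite{NR}. In (1), amalgamate by shortest paths truncated at $\delta$, as in~\cite{TZ}. A path through $Z_0,\dots,Z_\delta$ which avoids $C$ has length at least $\delta$, so (I5) holds with $m=\delta$. The Ramsey property is in~\cite{HN}.

For (2), we can \emph{cut} a homomorphism $h\colon Q\to W$ along any $P\subseteq W$. The \emph{pieces} are the atoms within $h^{-1}(P)$, and the components of $Q\setminus h^{-1}(P)$ together with the atoms meeting them. The roots of a piece are its points in $h^{-1}(P)$ and any roots of $Q$ it contains.

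Let $A_1,A_2\in\K$ agree on their intersection. Take witnesses $W_1,W_2$ which meet only there, and put $W=W_1\cup W_2$. If we cut along $W_1$, each piece outside $W_1$ that meets $W_1$ has its roots in $A_1\cap A_2$, and can be mapped into $W_1$ instead. The same holds for $W_2$. Thus $W$ is $\F$-free and $W^*$ induces both $W_i^*$. Cutting along $A_1A_2$ shows that $W^*$ induces on $A_1A_2$ the least member of $\K$ containing the relations of both $A_i$. So $\K$ has strong amalgamation. Put $A\ind{C}D$ iff $A\cap D\subseteq C$ and $ACD$ is this least amalgam of $AC$ and $CD$. Then (I1)--(I4) follow from leastness and the fact that a witness also witnesses all substructures. For (I5), glue witnesses for the sets $Z_jZ_{j+1}$ along the chain and cut along $C$. The part of a piece outside $C$ is connected and has at most $m$ elements, so it cannot meet both $Z_0$ and $Z_m$.

Recall that a structure is \emph{irreducible} iff any two of its points lie in a common tuple. A \emph{completion} of $X$ is a structure receiving a homomorphism from $X$ which is an embedding on irreducible substructures. Suppose that the irreducible substructures of $X$ of size at most $m$ lie in $\K$, and glue a witness to each of them to obtain $W$. A homomorphism $Q\to W$ meets at most $m$ points of $X$, and after cutting along $X$ the relation of each piece holds in $X$. Hence if all substructures of $X$ of size at most $m$ lie in $\K$, then $W$ witnesses $X$; so $\K$ is finitely bounded. If they merely have completions in $\K$, then $W^*$ induces a completion on $X$. Since acyclic relations extend to linear orders, the ordered members of $\K$ form a \emph{locally finite} subclass of the class of all finite ordered structures. By~\cite{HN}, every hereditary locally finite subclass with strong amalgamation is Ramsey.
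\end{proof}

Reducts of $B_\F$ defined without equality already capture the logic GMSNP of~\cite{BCLW}. Its dichotomy is listed as open in~\cite{BPR}; see~\cite{BMP,BFHP} for work on the edge-colouring problems it contains.

\begin{cor}
Every problem in GMSNP is in P or NP-complete.
\end{cor}

\begin{proof}
By~\cite{BKS}, a GMSNP sentence is a finite disjunction of sentences with connected forbidden patterns. For such a sentence, introduce a complement symbol for each existential relation, and let $\F$ consist of the patterns with negated atoms replaced by these symbols. Interpret an input symbol $T$ in $B_\F$ by the formula stating that $T$ holds and that, on each tuple formed from its arguments, exactly one of each existential relation and its complement holds. Existential relations may be restricted to tuples guarded by input atoms, so the CSP of this reduct is the problem defined by the sentence. Now discard redundant disjuncts. If a remaining one is NP-hard, then so is the disjunction: add to the input a disjoint copy of a structure accepted by this disjunct only.
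\end{proof}

\section{Ramsey-theoretic preliminaries}\label{sect:ramsey}

From now on, $B$ and $\Gamma$ are as in Theorem~\ref{thm:main}. Fix $\ell\geq 3$ which is at least the arity of every relation of $B$ and $\Gamma$ and the size of every bound. An \emph{ordered type} is a type in $(B,<)$. \emph{Reindexing} means passing from $(x_1,\dots,x_j)$ to a tuple $(x_{i_1},\dots,x_{i_k})$. Finite boundedness gives the following principle.
\begin{itemize}
\item[($*$)] If the tuples of length at most $\ell$ over a finite set $X$ are assigned types (or ordered types) compatibly with reindexing, then some map $X\to B$ realizes all of them.
\end{itemize}

Let $c$ be a tuple of distinct elements of $B$, and $V$ a finite linearly ordered set of \emph{marks}. A \emph{host} is a finite set $H\subseteq B\setminus c$ with a linear order, unrelated to $<$, and a weakly increasing marking $H\to V$. The \emph{marked type} of a tuple from $cH$ consists of its type over $c$ and the order and marks of its entries in $H$. A host is \emph{rich} iff it realizes all marked types of length at most $\ell$. An \emph{embedding} of $H$ is the restriction of an automorphism of $B$ fixing $c$. A \emph{copy} of $H$ in a host is an embedding into it which preserves order and marks.

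\begin{defn}
An $n$-ary \emph{behaviour} $G$ assigns an ordered type of length $j$ to any $n$ marked types of length $j\leq\ell$. It must commute with reindexing, and a relation of $\Gamma$ which holds in all arguments must hold in the value. A function $f$ \emph{behaves like $G$} on a rich host $H$ iff, for all tuples $x_1,\dots,x_n$ from $cH$ of the same length $j\leq \ell$, the ordered type of $f(x_1,\dots,x_n)$ is the value of $G$ on their marked types. We then call $G$ a behaviour of $f$.
\end{defn}

By ($*$), behaviours can be applied to tuples of any length. If $c$ is empty and there is just one mark, then marked types are ordered types. We call the corresponding behaviours \emph{plain}; they can be composed.

\begin{lem}\label{lem:canon}
For every rich host $H$ and all $n,N$ there is a host $H^+$ with the following property. For any $N$ homomorphisms from the substructure $(cH^+)^n$ of $\Gamma^n$ to $\Gamma$, there are copies $\iota_1,\dots,\iota_n$ of $H$ in $H^+$ such that each of the homomorphisms, composed with $(\iota_1,\dots,\iota_n)$, has a behaviour on $H$.
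\end{lem}

\begin{proof}
Choose $|V|-1$ further constants as separators. Any host can be realized in $(B,<)$ above $c$, independently from the separators over $c$, and so that the separators divide it according to its marks. By (I2) and (I3), the marked type of a tuple then determines its ordered type over all constants. Expansions of $(B,<)$ by constants are Ramsey~\cite{BPT}, so hosts have the Ramsey property. The lemma is the usual product version, obtained by applying this property to one coordinate and one marked type after the other.
\end{proof}

The following consequence of (I1), (I3) and (I4) is proved by induction on $k$, for the union $X_i\cdots X_k$ in place of $X_k$:
\begin{equation}\label{eq:markov}
\text{if } X_{i+1}\ind{X_i}X_0\cdots X_i \text{ for all } i, \text{ then } X_k\ind{X_i}X_0\cdots X_i \text{ for all } k\geq i.
\end{equation}

\begin{lem}[The moving lemma]\label{lem:move}
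Let a finite set $H\subseteq B\setminus c$ be partitioned into $N$ parts. Any two embeddings of $H$ are connected by a sequence of $2mN$ steps, each of which changes the embedding on at most one part.
\end{lem}

\begin{proof}
Start with an embedding $\phi$ and go through the parts $m$ times. At each step, replace the image of the current part by a tuple of the same type over $c$ and the images of the other parts, independent over these from everything chosen so far. Let $Z_j$ consist of $c$ and the image after $j$ rounds. These sets intersect pairwise in $c$, so $Z_m\ind{c}Z_0$ by~\eqref{eq:markov} and (I5). By uniqueness in (I2), every embedding $\psi$ with $\psi(H)\ind{c}\phi(H)$ can thus be reached from $\phi$ in $mN$ steps. Choose $\psi$ independent from both given embeddings.
\end{proof}

The bound does not depend on $|H|$, and this allows us to apply Lemma~\ref{lem:canon} to all steps at once.

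\begin{lem}[The hardness lemma]\label{lem:hard}
Fix $c$ and $V$. Suppose that $\xi$ assigns a coordinate to every behaviour of a polymorphism of $\Gamma$, and that $\xi(G^\rho)=\rho(\xi(G))$. Suppose also that $\xi(G)=\xi(G')$ whenever there is a mark $v$ such that $G$ and $G'$ agree on all arguments in which $v$ does not occur. Then $\Gamma$ is hard.
\end{lem}

\begin{proof}
Fix a rich host $H_0$. For $k\geq1$, let $H_k$ be large enough for Lemma~\ref{lem:canon} applied to $H_0$, all arities up to $k$, and $2m|V|k+1$ functions. We may assume that $H_k$ contains a copy of $H_{k-1}$.

Let $f$ be an $n$-ary polymorphism and $\rho\colon[n]\to[n']$, where $n,n'\leq k$. Suppose that $f\circ(\psi_1,\dots,\psi_n)$ behaves like $G$ and $f^\rho\circ(\phi_1,\dots,\phi_{n'})$ behaves like $G'$ on $H_k$, where the $\psi_i$ and $\phi_i$ are embeddings. Using Lemma~\ref{lem:move}, with the parts given by the marks, move $\phi_{\rho(i)}$ to $\psi_i$ for one $i$ after the other. Each stage $(\chi_1,\dots,\chi_n)$ gives a restriction of a polymorphism,
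\[
(x_1,\dots,x_{n'})\mapsto f(\chi_1x_{\rho(1)},\dots,\chi_nx_{\rho(n)}).
\]
By the choice of $H_k$, all of these have behaviours on common copies of $H_0$. The first is $G'$, the last is $G^\rho$, and consecutive ones agree on all arguments avoiding some mark. Hence $\xi(G')=\rho(\xi(G))$.

Taking $\rho$ to be the identity, we see that all behaviours of $f$ on embeddings of $H_n$ have the same value under $\xi$. Assign this value to $f$. The assignment preserves minors by the above. By Lemma~\ref{lem:canon}, it depends only on the restriction of $f$ to $(cH_n^+)^n$.
\end{proof}

\section{Unary functions}\label{sect:unary}

We use without comment that, by $\omega$-categoricity, homomorphisms to $\Gamma$ from all its finite substructures give rise to an endomorphism, which can be chosen to avoid any sorts that they all avoid.

\begin{lem}\label{lem:sorts}
It suffices to prove Theorem~\ref{thm:main} when every sort is a relation of $\Gamma$.
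\end{lem}

\begin{proof}
Take a minimal set of sorts whose union contains the image of an endomorphism, and restrict $B$ and $\Gamma$ to this union. The hypotheses on $B$ are inherited, and $\Gamma$ is replaced by a homomorphically equivalent structure. Now no endomorphism misses a sort.

We claim that every endomorphism $h$ maps each sort into one sort. Suppose that $h$ sends two elements $x,y$ of the same sort to different sorts. Apply Lemma~\ref{lem:canon} to $h$, with $c=(x,y)$ and one mark. The resulting behaviour assigns to each $z\in B$ a sort $s(z)$, depending only on the type of $z$ over $c$. Each finite subset of $\Gamma$ has a homomorphism to $\Gamma$ which sends every $z$ into $s(z)$. If $z\ind{\emptyset}c$, then $s(z)=\pi(\alpha)$ depends only on the sort $\alpha$ of $z$. Every finite set can be moved to consist of such elements. So $\pi$ is onto, hence a permutation, and by iteration every finite set has a homomorphism acting as $\pi^{-1}$ on sorts.

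Call an element $z$ of sort $\alpha$ \emph{deviant} iff $s(z)\neq\pi(\alpha)$. One of $x,y$ is deviant. There is a deviant $z$ such that no $z'\neq z$ with $z'\ind{z}c$ is deviant. Otherwise (I2) would give distinct deviant elements $z_0,\dots,z_m$ with $z_{j+1}\ind{z_j}cz_0\cdots z_j$, and then $z_m\ind{\emptyset}c$ by (I5), which is absurd. Let $\alpha$ be the sort of this $z$. Given a finite set $X$ and $u\in X$ of sort $\alpha$, move $X$ so that $u=z$ and $X\ind{z}c$. Applying the behaviour and then $\pi^{-1}$ changes the sort of $u$ and of no other element of $X$. By repeating this we can remove the sort $\alpha$ from any finite set. This contradiction proves the claim.

So every endomorphism permutes the sorts. Let $f$ be a polymorphism, and let $\pi_f$ be the permutation induced by $x\mapsto f(x,\dots,x)$. Given $x_1,\dots,x_n\in\alpha$, take $u\in\alpha$ independent from all of them. The pairs $(x_i,u)$ have the same type. Hence $f(x_1,\dots,x_n)$ and $f(u,\dots,u)$ are images of two elements of $\alpha$ under one endomorphism, and so $f(\alpha^n)\subseteq\pi_f(\alpha)$. For each permutation $\pi$ that occurs, fix an endomorphism $h_\pi$ inducing $\pi^{-1}$. The map $f\mapsto h_{\pi_f}\circ f$ preserves minors, is uniformly continuous, and yields polymorphisms preserving every sort. Thus if the expansion of $\Gamma$ by the sorts is hard, so is $\Gamma$. Finally, $\CSP(\Gamma)$ is a restriction of the CSP of this expansion.
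\end{proof}

We assume from now on that the sorts are relations of $\Gamma$.

\begin{lem}\label{lem:kernel}
Let $G$ be an $n$-ary behaviour with empty $c$. Suppose that $G$ identifies the two entries of the marked pairs $(x_i,y_i)_{i\leq n}$, and let $J=\{i \mid x_i=y_i\}$.
\begin{enumerate}
\item $G$ identifies the entries of all pairs $(x_i,x_i')$ in which $x_i'$ has the sort and mark of $x_i$, and $x_i'=x_i$ for $i\in J$.
\item $G$ identifies the entries of all pairs with the same sorts, the same marks, and the same set $J$ as $(x_i,y_i)_{i\leq n}$.
\end{enumerate}
\end{lem}

\begin{proof}
For $i\notin J$, Lemma~\ref{lem:move} gives a sequence $x_i=x^0,y^0,x^1,\dots,y^{L-1},x^L=x_i'$ in which all $(x^k,y^k)$ and $(x^{k+1},y^k)$ have the type of $(x_i,y_i)$. As $B$ has no algebraicity, we may choose the $y^k$ outside $\{x^0,\dots,x^L\}$. Mark and order these elements so that all these pairs have the marked type of $(x_i,y_i)$, and $(x^0,x^L)$ is ordered as prescribed. For $i\in J$ take constant sequences. Then $G$ identifies consecutive terms, which gives (1). For (2), we may write the new pairs as $(x_i,y_i')$. By (1), with the roles of $x_i$ and $y_i$ exchanged, $G$ identifies $(y_i)$ with $(y_i')$.
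\end{proof}

Call a pair of elements \emph{firm} iff no endomorphism of $\Gamma$ identifies them. If an endomorphism minimizes the size of the image of a finite set, then distinct elements of that image form firm pairs. So Lemma~\ref{lem:canon} gives a plain unary behaviour $e$ in whose values any two distinct entries are firm. We fix $e$.

By Lemma~\ref{lem:kernel}, every plain unary behaviour is injective or constant on each sort. A sort is \emph{thick} iff $e$ is injective on it, and \emph{thin} otherwise. A thick sort contains a firm pair, so every plain unary behaviour is injective on it.

\section{Producing a cyclic operation on patterns}\label{sect:patterns}

The \emph{pattern} of a tuple consists of the sorts of its entries and the equalities between those entries whose sort is thick. Let $G$ be a plain behaviour. By Lemma~\ref{lem:kernel}, the pattern of $G(e(a_1),\dots,e(a_n))$ depends only on the patterns of the $a_i$. We call this the \emph{action} of $G$ on patterns. These actions form a clone, which is idempotent by the last paragraph of Section~\ref{sect:unary}.

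\begin{prop}\label{prop:patterns}
If $\Gamma$ is not hard, then for every sufficiently large prime $p$ some plain $p$-ary behaviour acts cyclically on patterns.
\end{prop}

\begin{proof}
Patterns are determined by their restrictions to pairs. So by Fact~\ref{fact:cyclic} it suffices to show that $\Gamma$ is hard if the patterns of pairs have a projective factor. By remark~(c), we then have one of two cases. Either the sorts have a projective factor $(S,\sim)$, or the two patterns $=$ and $\neq$ over some thick sort $\alpha$ form one. Let $\xi(G)$ be the coordinate onto which a plain behaviour $G$ projects in this factor.

Now let $G$ be a behaviour with marks $\{1,2\}$ and empty $c$. For $\mu\in\{1,2\}^n$, let $G_\mu$ be the plain behaviour obtained by giving all entries of the $i$-th argument the mark $\mu_i$. We show that $\xi(G_\mu)$ does not depend on $\mu$. Then $G\mapsto\xi(G_{(1,\dots,1)})$ satisfies the hypotheses of Lemma~\ref{lem:hard}, and we are done. So suppose that $\mu,\mu'$ differ in just one coordinate, say the first, and that $\xi(G_\mu)=i\neq j=\xi(G_{\mu'})$.

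\textbf{Case 1.} The factor consists of sorts. Let $U$ be one $\sim$-class. Define a plain behaviour as follows. Give the entries of the first argument the mark $\mu_1$ if their sort is in $U$, and $\mu_1'$ otherwise. Reorder them by mark, keeping the order among entries of equal mark. Mark the other arguments according to $\mu$, and apply $G$. On $S/{\sim}$, this behaviour returns its $i$-th argument if the first argument is $U$, and its $j$-th argument otherwise. That is not a projection, a contradiction.

\textbf{Case 2.} The factor is $\{=,\neq\}$ over $\alpha$. By symmetry assume $j\neq1$. Let $X$ be a large finite substructure of $\Gamma$, and $Y=(X\cap\alpha)^2$. Choose a homomorphism $\phi\colon X^2\to\Gamma$ with as many values on $Y$ as possible. Suppose that $\phi(z)=\phi(z')$ for distinct $z,z'\in Y$, and let $\psi\colon X^2\to X$ be a projection separating them. Apply $G$ with $\psi$ as the $j$-th argument and $\phi$ as all other arguments. Use the marks $\mu$, except that in the first argument the element $\phi(z)$ receives the mark $\mu_1'$. This gives a homomorphism $\phi'\colon X^2\to\Gamma$.

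Let $K$ be the class of $z$ in $Y$ under the kernel of $\phi$. Then $\phi'$ has the same kernel as $\psi$ on $K$, and the same kernel as $\phi$ on $Y\setminus K$. It does not identify an element of $K$ with one of $Y\setminus K$. For such elements differ in all arguments except possibly the $j$-th, so that by Lemma~\ref{lem:kernel}(1) the behaviour $G_\mu$ would identify tuples differing in the $i$-th argument. Thus $\phi'$ has more values on $Y$ than $\phi$, which is impossible.

Hence $\phi$ is injective on $Y$. By Lemma~\ref{lem:canon} we obtain a plain binary behaviour which is injective on $\alpha^2$. It does not act as a projection on $\{=,\neq\}$, a contradiction.
\end{proof}

\section{Local operations on injective tuples}\label{sect:local}

\subsection{Frames}
A \emph{frame} consists of a tuple $c$ of distinct elements of $B$, with at most one from each thin sort, and a finite linearly ordered set $V$ of \emph{vertices}, each with a prescribed thick sort. Subsets of $V$ are \emph{faces}. A \emph{label} of a face $t$ is the type of a tuple $(c,(x_v)_{v\in t})$ of distinct elements with the prescribed sorts. We write $D_t(c)$ for the set of these labels.

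Let $c'$ be a tuple of distinct elements with the same sorts as $c$. An $n$-ary \emph{local operation from $c$ to $c'$} is a family of maps $D_t(c)^n\to D_t(c')$, one for each face $t$, with two properties. The maps commute with restriction to subfaces. And every atomic formula of $\Gamma$ about the constants and vertices which holds in all arguments holds in the value. Two local operations \emph{agree off} a face $Z$ iff they agree on all faces not containing $Z$. In that case we may choose between them depending on the labels of the arguments at $Z$, and the result is again a local operation. We refer to this as \emph{gluing}.

Say that $c$ \emph{reaches} $c'$ iff there is a unary local operation from $c$ to $c'$. Call $c$ \emph{stable} iff it is reached by every tuple it reaches. As there are only finitely many types, every $c$ reaches a stable tuple.

For stable $c$, choose a unary local operation $r$ from $c$ to $c$ whose ranges $R_t$ have the least total size. Passing to a power, we may assume $r\circ r=r$. Local operations of the system $R=(R_t)_t$ are defined in the obvious way. By minimality the unary ones are bijective; we call them \emph{twists}. They form a finite group. A twist is \emph{supported on $Z$} iff it agrees with the identity off $Z$. For each $c'$ reached by $c$, fix a unary local operation $r_{c'}$ from $c'$ to $c$ with values in $R$. Let $\I$ be the clone of idempotent local operations of $R$, and regard each $R_t$ as an algebra under $\I$.

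\begin{prop}\label{prop:local}
If $\Gamma$ is not hard, then no algebra $R_t$ of a stable frame has a projective factor.
\end{prop}

We first show that polymorphisms give local operations. Applying $e$ to labels, ordered with the constants first and the vertices as in $V$, gives a unary local operation $e_V$ from $c$ to some tuple $c_e$. For a behaviour $G$ over $c_e$ with marks $V$, put
\[
\bar G(a_1,\dots,a_n)=G(e_V(a_1),\dots,e_V(a_n)),
\]
where each vertex is marked by itself and the order of the value is forgotten.

\begin{lem}\label{lem:bar}
If $G$ is a behaviour of a polymorphism $f$, then $\bar G$ is a local operation.
\end{lem}

\begin{proof}
We only have to show that the values have distinct entries. The constants remain distinct because the entries of $c_e$ are pairwise firm. Suppose that $\bar G(a_1,\dots,a_n)$ identifies a vertex $v$ with another vertex or a constant. Realize the $a_i$, each with its own copy of $c$, so that $v$ is the same element $x$ in all of them. Take $x'\neq x$ of the same type as $x$ over all other elements used. Add $x'$ to each $a_i$, directly after $x$ in the order, and apply $e$. In the $n$ results, the pair $(x,x')$ has one and the same firm type. Give both $x$ and $x'$ the mark $v$. Then $G$ identifies each of them with the same vertex or constant, and hence with one another. So $f$ identifies two tuples whose coordinates form pairs of one firm type. Composing $f$ with automorphisms yields an endomorphism which identifies a firm pair, a contradiction.
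\end{proof}

\subsection{Undoing the influence of a constant}
Fix a stable frame, a number $N$, and an element $y^*\notin c$ of a thick sort, and put $c^+=(c,y^*)$. An \emph{attachment} on a face $Z$ is an $N$-tuple of labels in $D_Z(c^+)$ which all give the same label when $y^*$ is forgotten. This label is the \emph{base} of the attachment, and we require it to lie in $R_Z$.

Let $\beta$ be an attachment on $Z$, and let $a\in R_t$ extend its base. The \emph{free extension} $\beta\up a$ is the attachment on $t$ with base $a$ which extends $\beta$ and satisfies $x_t\ind{cx_Z}y^*$ in each component. It exists and is unique by (I1) and (I2). By (I3), its restrictions to faces containing $Z$ are free extensions of $\beta$. By (I4), a free extension of a free extension is free. An attachment is \emph{reduced} iff it is not a free extension of its restriction to a proper subface. Every attachment is a free extension of a reduced restriction.

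For reduced attachments $\beta$ on $Z$ and $\beta'$ on $Z'$, write $\beta\to\beta'$ iff $Z\not\subseteq Z'$ and $\beta'$ is a restriction of a free extension of $\beta$.

\begin{lem}
The relation $\to$ has no cycles.
\end{lem}

\begin{proof}
Suppose that $\beta_0\to\dots\to\beta_s=\beta_0$, and repeat this cycle periodically. Let $Z_j$ be the face of $\beta_j$. Then $Z_\infty=\bigcap_j Z_j$ is a proper subface of $Z_0$. Fix one of the $N$ components, and realize it for $\beta_0$ by $y^*$ and a set $X_0\supseteq c$. Given $X_j$, keep $c$ and the elements for $Z_j\cap Z_{j+1}$. For $Z_{j+1}\setminus Z_j$ choose new elements of the type over $X_j$ prescribed by the free extension, independent over $X_j$ from $y^*$ and all earlier elements. The resulting set $X_{j+1}$ realizes, with $y^*$, the chosen component of $\beta_{j+1}$.

Let $C$ consist of $c$ and the elements for $Z_\infty$. The sets $y^*X_0,X_s,X_{2s},\dots,X_{ms}$ intersect pairwise in $C$. By~\eqref{eq:markov} and (I5) we get $X_{ms}\ind{C}y^*$. This holds for every component, so $\beta_0$ is a free extension of its restriction to $Z_\infty$, a contradiction.
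\end{proof}

The \emph{rank} of a reduced attachment is the length of the longest $\to$-path starting at it.

\begin{lem}\label{lem:twists}
Let $F$ assign a label in $R_t$ to each attachment on $t$, for every face $t$. Suppose that $F$ commutes with restriction, that every atomic formula of $\Gamma$ true in the base of $\gamma$ is true in $F(\gamma)$, and that $F$ sends each free extension of the attachment on $\emptyset$ to its base. Then for each reduced $\beta$ on a face $Z\neq\emptyset$ there is a twist $\tau_\beta$ supported on $Z$ such that
\begin{equation}\label{eq:sift}
F(\gamma)=w_\gamma(\text{base of }\gamma)\quad\text{for every attachment }\gamma.
\end{equation}
Here $w_\gamma$ is the composition of the $\tau_\beta$ over all reduced restrictions $\beta$ of $\gamma$ to non-empty faces. They are applied in order of decreasing rank, with ties broken by a fixed order of the faces.
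\end{lem}

\begin{proof}
By induction on the rank of $\beta$, we define $\tau_\beta$ and prove~\eqref{eq:sift} for the free extensions of $\beta$. For the attachment on $\emptyset$ this holds by assumption, since $w_\gamma$ is then the empty composition.

Let $\beta$ be reduced on $Z\neq\emptyset$, and let $\gamma=\beta\up a$ be an attachment on $t$. Any other reduced restriction of $\gamma$ lies on a face not containing $Z$, and so has smaller rank than $\beta$. The twists of these restrictions are already defined. Let $v_\gamma$ be their composition in the prescribed order, and put
\[
\tau_\beta(a)=v_\gamma^{-1}(F(\gamma)).
\]
On all labels that do not extend the base of $\beta$, let $\tau_\beta$ be the identity. Then~\eqref{eq:sift} holds for $\gamma$, and $\tau_\beta$ preserves atomic formulas.

It remains to check restriction to a subface $t'\subseteq t$. Twists supported on faces not contained in $t'$ act trivially on $R_{t'}$. If $Z\subseteq t'$, then $\gamma|_{t'}=\beta\up(a|_{t'})$, so the definitions on $t$ and $t'$ agree. If $Z\not\subseteq t'$, then $\gamma|_{t'}$ is a free extension of an attachment of smaller rank, so~\eqref{eq:sift} holds for it. Moreover, $v_\gamma$ acts on $R_{t'}$ as $w_{\gamma|_{t'}}$ does. Hence $\tau_\beta(a)|_{t'}=a|_{t'}$. So $\tau_\beta$ is a unary local operation of $R$, that is, a twist, and it is supported on $Z$.
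\end{proof}

Note that if $\gamma$ is itself reduced, then $\tau_\gamma$ is applied first in $w_\gamma$.

\subsection{Small steps do not change the projection}
Suppose that some algebra $R_t$ of some stable frame has a projective factor $(S,\sim)$. Choose $|t|$ minimal over all stable frames, and then $S$ minimal. By remark~(c), all labels in $S$ agree on every proper subface of $t$. For $g\in\I$, let $\xi(g)$ be the coordinate onto which $g$ projects on $S/{\sim}$.

\begin{lem}\label{lem:key}
If $g,g'\in\I$ agree off $\{y\}$ for some $y\in V$, then $\xi(g)=\xi(g')$.
\end{lem}

\begin{proof}
This is clear if $y\notin t$. Suppose that $y\in t$ and $\xi(g)\neq\xi(g')$. Taking minors, we may assume that $g,g'$ are binary with $\xi(g)=1$ and $\xi(g')=2$. If $t=\{y\}$, glue them: use $g'$ if the first argument at $t$ lies in a fixed $\sim$-class, and $g$ otherwise. The result lies in $\I$ and is not a projection on $S/{\sim}$, a contradiction. So $Z=t\setminus\{y\}$ is non-empty.

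\textbf{Step 1.} \emph{If a twist $u$ is supported on $Z$ and $s,u(s)\in S$, then $s\sim u(s)$.}

The twists $k(a)=g(a,u(a))$ and $k'(a)=g'(a,u(a))$ agree off $\{y\}$. They also agree off $Z$, by idempotency, and hence they agree off $t$. Glue them by using $k'$ on the labels extending $s$, and $k$ on all others. The result is a twist, and at $t$ it differs from the bijection $k$ in at most one place. Therefore $k'(s)=k(s)$, and so $u(s)\sim k'(s)=k(s)\sim s$.

\textbf{Step 2.} Call a tuple of labels in $R$ \emph{close} iff its entries agree on all subfaces not containing $y$. \emph{For every sufficiently large prime $p$ and every power $N$ of $p$, there is an idempotent $N$-ary operation $w$, defined on close tuples, with the following properties. It commutes with restriction and preserves atomic formulas. For $a\in S^N$, its values on $a$ and on the cyclic shift of $a$ differ by a twist supported on $Z$.}

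Choose $c^+=(c,y^*)$ to realize the common restriction of the labels in $S$ to $\{y\}$. Then $c^+$ forms a frame with the whole vertex set $V$, and it reaches a stable tuple. Since $|Z|<|t|$, Fact~\ref{fact:cyclic} and remark~(a) give an $N$-ary local operation $q$ from $c^+$ to some tuple $(c',y')$ which is cyclic on the face $Z$.

Extending labels independently from $y^*$, applying $q$, and forgetting $y'$ shows that $c$ reaches $c'$. For an attachment $\gamma$, let $F(\gamma)$ be the result of forgetting $y'$ in $q(\gamma)$ and applying $r_{c'}$. On the free extensions of the attachment on $\emptyset$, this defines a twist $u_0$. Replace $r_{c'}$ by $u_0^{-1}r_{c'}$ in the definition of $F$. Now Lemma~\ref{lem:twists} applies.

Let $a=(a_1,\dots,a_N)$ be a close tuple on a face $t'$. If $y\notin t'$, or if some $a_i$ differs on $\{y\}$ from the labels in $S$, put $w(a)=a_1$. Otherwise, renaming $y$ as $y^*$ turns $a$ into an attachment $\gamma$ on $t'\setminus\{y\}$. Renaming $y'$ as $y$ turns $q(\gamma)$ into a label $o\in D_{t'}(c')$. Put
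\[
w(a)=w_\gamma^{-1}\,u_0^{-1}\,r_{c'}(o).
\]
This preserves atomic formulas. By~\eqref{eq:sift}, the restriction of $w(a)$ to $t'\setminus\{y\}$ is the common restriction of the $a_i$. The definition also commutes with restriction to subfaces containing $y$, because factors of $w_\gamma$ supported on faces not contained in the subface act trivially on it.

Let $a\in S^N$, and let $\gamma,\gamma'$ be the attachments on $Z$ obtained from $a$ and from its shift. They give the same label $o$, since $q$ is cyclic on $Z$. They agree on the proper subfaces of $Z$, since the labels in $S$ agree on the proper subfaces of $t$. Thus $w_\gamma=v\tau$ and $w_{\gamma'}=v\tau'$ for one twist $v$ and twists $\tau,\tau'$ supported on $Z$. So the two values of $w$ differ by $\tau'^{-1}\tau$.

Finally, $x\mapsto w(x,\dots,x)$ is a twist supported on $\{y\}$. Composing $w$ with its inverse makes $w$ idempotent. The other properties persist, since conjugates of a twist supported on $Z$ are supported on $Z$.

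\textbf{Step 3.} Take a large prime $p$, and index coordinates by $\mathbb Z_p$. Define $b_0,\dots,b_{p-1}\in\I$ by
\[
b_i(x_0,\dots,x_{p-1})=g_{p-1}(\cdots g_2(g_1(x_0,x_1),x_2)\cdots,x_{p-1}),
\]
where $g_j=g'$ if $j=i$, and $g_j=g$ otherwise. These operations agree off $\{y\}$, and $\xi(b_i)=i$. Let $\mathcal H$ be the finite set of $p$-ary members of $\I$ which agree with $b_0$ off $\{y\}$. By idempotency,
\[
\sigma(h)=h(b_1,\dots,b_{p-1},b_0)
\]
defines a map $\mathcal H\to\mathcal H$. It satisfies $\xi(\sigma h)=\xi(h)+1$.

Let $h$ be a periodic point of $\sigma$. Its period is a multiple of $p$, say $dN$, where $N$ is a power of $p$ and $p\nmid d$. Put $h_j=\sigma^{dj}h$ for $j\in\mathbb Z_N$. The values of the $h_j$ on any argument form a close tuple, so $h^*=w(h_0,\dots,h_{N-1})$ is defined and lies in $\mathcal H$. Since $\sigma^d$ acts by precomposition,
\[
\sigma^dh^*=w(h_1,\dots,h_{N-1},h_0).
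\]
On any argument from $S^p$, the operations $h_j$, $h^*$ and $\sigma^dh^*$ take values in $S$. By Steps 2 and 1, the values of $h^*$ and $\sigma^dh^*$ are $\sim$-equivalent. Hence $\xi(h^*)=\xi(\sigma^dh^*)=\xi(h^*)+d$, contradicting $p\nmid d$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
Suppose that there is a projective factor, and choose it as above. Let $G$ be a behaviour of a polymorphism, over $c_e$ and with marks $V$. By Lemma~\ref{lem:bar}, $\bar G$ is a local operation from $c$ to some $c'$, and identifying its variables shows that $c$ reaches $c'$. Restrict $r_{c'}\circ\bar G$ to $R$, and compose it with the inverse of the twist obtained by identifying its variables. This gives an operation $G^\natural\in\I$.

The map $G\mapsto G^\natural$ preserves minors. If $G$ and $G'$ agree on all arguments avoiding a mark $y$, then $G^\natural$ and $G'^\natural$ agree off $\{y\}$. By Lemma~\ref{lem:key}, the map $G\mapsto\xi(G^\natural)$ satisfies the hypotheses of Lemma~\ref{lem:hard}. Hence $\Gamma$ is hard.
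\end{proof}

\section{The reduction to a finite template}\label{sect:reduction}

The operations from Section~\ref{sect:local} can be used only once the equalities between the variables of an instance are known. We therefore build a finite template whose solutions fix these equalities, and record the remaining information as terms to be evaluated afterwards.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Assume that $\Gamma$ is not hard. Let $d$ bound the number of types of tuples of length at most $\ell$ plus the number of sorts. By Proposition~\ref{prop:patterns}, there are a prime $p>d$ and a plain $p$-ary behaviour acting cyclically on patterns. Let $G$ be its composition with $(e,\dots,e)$.

Consider the variety generated by all algebras with at most $d$ elements and one cyclic $p$-ary operation, denoted by $w$. Its free algebra $M(X)$ on a finite set $X$ is finite, and maps between sets extend to homomorphisms between free algebras. For $\mu_i\in M(X_i)$, define $\mu_1\otimes\dots\otimes\mu_p\in M(X_1\times\dots\times X_p)$ by nested substitution. That is, replace each generator $x_1$ in $\mu_1$ by a copy of $\mu_2$ with generators $(x_1,x_2)$, and so on. This construction commutes with maps between the sets $X_i$.

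\emph{The template.} For $j\leq\ell$ and a pattern $\pi$ of length $j$, let $T(\pi)$ be the set of ordered types with pattern $\pi$. Let $E_j$ be the disjoint union of the algebras $M(T(\pi))$ over these $\pi$. The finite structure $E$ has the disjoint union of the $E_j$ as its domain. Its relations are
\begin{itemize}
\item the graphs of the maps $E_j\to E_i$ induced by reindexing;
\item for each $j$-ary relation of $\Gamma$, the set of those elements of $E_j$ which are generated by ordered types satisfying it.
\end{itemize}
For $\mu_1,\dots,\mu_p\in E_j$, let $G_*(\mu_1,\dots,\mu_p)\in E_j$ be the image of $\mu_1\otimes\dots\otimes\mu_p$ under the homomorphism induced by $G$. As $G$ acts cyclically on patterns, the $p$ cyclic shifts of the arguments give values in the same algebra $M(T(\pi))$. So we can form
\[
w\bigl(G_*(\mu_1,\dots,\mu_p),\ G_*(\mu_2,\dots,\mu_p,\mu_1),\ \dots,\ G_*(\mu_p,\mu_1,\dots,\mu_{p-1})\bigr).
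\]
This operation is cyclic and preserves the relations of $E$. Extend it by a constant value to arguments from different sets $E_j$. We obtain a cyclic polymorphism of $E$, so $\CSP(E)$ is in P.

\emph{The reduction.} Given an instance of $\CSP(\Gamma)$ with variable set $X$, introduce a variable for each tuple over $X$ of length at most $\ell$. Impose the reindexing constraints, and the unary constraint corresponding to each constraint of the instance. A solution in $\Gamma$ gives a solution in $E$, by assigning to each tuple its ordered type.

Conversely, let $(\mu_{\bar x})$ be a solution in $E$. It assigns compatible patterns $\pi_{\bar x}$ to the tuples. These give each variable a sort and, since $\ell\geq3$, define an equivalence relation on the variables of thick sort. Let $V$ be the set of classes, ordered arbitrarily.

Given an ordered type $a$, extend it by one element of each thin sort and apply $e$. Call the result, without its order, $a^e$. It does not depend on the extension: two extensions can be amalgamated over $a$, and $e$ is constant on thin sorts. In particular, the added elements always yield the same type of tuple $c$, and $(c,V)$ is a frame. If $a\in T(\pi_{\bar x})$, then $a^e$ is a label of the face $t(\bar x)$ formed by the classes of the thick variables in $\bar x$. The thin variables are represented by constants.

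Choose a unary local operation $u$ from $c$ to a stable tuple, with values in the corresponding system $R$. By Proposition~\ref{prop:local}, Fact~\ref{fact:cyclic} and remark~(b), there is a $p$-ary local operation of $R$ which is cyclic on all faces of size at most $\ell$. With this operation, the sets $R_t$ for these faces are algebras in our variety. Hence $a\mapsto u(a^e)$ extends to a homomorphism
\[
M(T(\pi_{\bar x}))\to R_{t(\bar x)}.
\]
The image of $\mu_{\bar x}$ determines a type for $\bar x$. These types are compatible with reindexing, because restriction maps are homomorphisms. They satisfy the constraints, because the labels satisfying an atomic formula form a subalgebra. By ($*$), they are realized by a map $X\to B$, and this map is a solution of the given instance.
\end{proof}

\end{document}
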